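\documentclass[10pt,twoside]{article}
\usepackage{amsmath,amssymb,amsthm,mathptmx,hyperref}
\usepackage[inner=2.4cm,outer=2.65cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\f}[1]{\pmb{#1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\Hm}{\mathcal{H}^1}
\newcommand{\de}{\,\mathrm{d}}
\newcommand{\di}{\nabla\cdot}
\newcommand{\curl}{\nabla\times}
\newcommand{\pt}{\partial_t}
\newcommand{\sy}[1]{(\nabla #1)_{\mathrm{sym}}}
\newcommand{\sk}[1]{(\nabla #1)_{\mathrm{skw}}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\vv}{\tilde{\f v}}
\newcommand{\dd}{\tilde{\f d}}
\newcommand{\qq}{\tilde{\f q}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\osc}{osc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{rem}[theorem]{Remark}
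\newtheorem{defi}[theorem]{Definition}

\title{Global weak solutions and weak-strong uniqueness for nematic flows with anisotropic elasticity in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Ericksen--Leslie system with the Oseen--Frank energy and arbitrary positive Frank constants, the norm restriction being relaxed by a double-well potential. For all data of finite energy, we construct global weak solutions in three dimensions. The momentum balance holds in conservation form, with no defect measure in the Ericksen stress. The solutions satisfy the energy inequality without Parodi's relation and enjoy weak-strong uniqueness. The same results hold for the Beris--Edwards system with a cubic elastic term stabilized by a quartic one. The main tool is a strong compactness theorem for anisotropic quasilinear systems, whose proof uses no monotonicity formula.
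\end{abstract}
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The subject of this article is the global solvability of the three-dimensional Ericksen--Leslie model \cite{Erick,leslie} for the free energy that Leslie proposed for it, the Oseen--Frank energy. As soon as the twist and bend constants differ, the leading elastic coefficients depend on the director. The director equation is then a nondiagonal quasilinear system with quadratic growth in the gradient. The dissipation no longer provides an $H^2$-estimate, and the Ericksen stress is only bounded in $L^1$.

Emmrich and Lasarzik proved existence \cite{ELexist} and weak-strong uniqueness \cite{ELws} for the relaxed model when the principal part is linear, and existence also when it is close to linear. The general Oseen--Frank energy is explicitly left out in \cite{ELexist}. We prove both results for this energy, with no smallness of the data or of the anisotropy. The proof also applies to the Beris--Edwards model, where the same obstacle arises.

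The central step is to show that the gradients of approximate solutions converge strongly. For the Dirichlet energy, concentrations are analyzed by means of a monotonicity formula, and no such formula is known here. We replace it by an extremal argument. If small energy did not imply regularity, there would be a concentration curve with least energy per unit length. Since the stress is divergence-free and its trace is the energy density, such a curve is straight and has no gaps, so that one of its halves is again extremal. Repeated halving leads down to a scale at which the solution is known to be regular. It follows that concentrations lie on a set of finite length. This set has zero capacity, and testing the equation with the director shows that it carries no energy.

\subsection{Review of known results}

For the Dirichlet energy with a double-well potential, global weak solutions were obtained by Lin and Liu \cite{linliu1,linliu3} and, for the general Leslie stress, by Cavaterra, Rocca and Wu \cite{CRW}. The class of energies in \cite{ELexist} contains a damped version of the Oseen--Frank energy with small anisotropic terms. Weak-strong uniqueness is proved in \cite{ELws} for solutions that fulfill an energy inequality, and such solutions are obtained there under Parodi's relation.

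For the full Oseen--Frank energy and a director of unit length, Hong and Xin \cite{hongxin} constructed global weak solutions in two dimensions, and Hong, Li and Xin \cite{HLX} constructed local strong solutions in three. Lasarzik \cite{masse,weakstrong} proved global existence and weak-strong uniqueness of measure-valued solutions. For the relaxed anisotropic system with noise, maximal strong solutions were recently studied by Wu and Feng \cite{wufeng}.

Global weak solutions of the Beris--Edwards system are known for constant elastic coefficients, see Paicu and Zarnescu \cite{PZ} and Zhang, Soe and Xu \cite{ZSX}. In the presence of the cubic elastic term, which allows three distinct Frank constants, Liu, Wu and Xu \cite{LWX} proved global well-posedness in two dimensions for an order parameter that is small in $L^\infty$.

We borrow several ideas. The analysis of defect measures follows the pattern set by Lin \cite{lin} for harmonic maps and used by Lin and Wang \cite{linwang} for nematic flows with the director in a hemisphere. Both works rest on monotonicity. A compactness theorem for quadratic stresses also appears in recent work on the Liouville equation \cite{FWWW}. Lemmas~\ref{lem:decay} and~\ref{lem:min} adapt the partial regularity theory of Giaquinta and Giusti \cite{GG}, and \eqref{sign} is a one-sided condition of a classical type. The time discretization uses De Giorgi's variational interpolation \cite[Chapter~3]{AGS}. The relative energy method is taken from \cite{ELws,weakstrong}.

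\subsection{Notation}

Throughout, $\Omega\subset\R^3$ is a bounded Lipschitz domain and $T>0$ is arbitrary. We write $(\nabla\f d)_{ij}=\partial_j\f d_i$, and the divergence of a matrix is taken row by row. The norm and the inner product of $L^2$ are $\|\cdot\|$ and $(\cdot,\cdot)$. The spaces $\f L^2_\sigma$, $\f H^1_{0,\sigma}$ and $\f W^{1,6}_{0,\sigma}$ are the closures of the space $\mathcal C^\infty_{c,\sigma}$ of solenoidal test functions in the respective norms. We abbreviate $L^p(0,T;X)$ by $L^p(X)$, and $\mathcal C_w$ stands for weakly continuous functions. Further, $\jp{\f h}:=(1+|\f h|^2)^{1/2}$, $\Hm$ is the one-dimensional Hausdorff measure, and $\osc$ is the essential oscillation. The letters $c$ and $C$ denote generic positive constants. Subsequences are not relabeled.

\section{Model and main results}

We study the system of \cite{ELexist,ELws},
\begin{subequations}\label{sys}
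\begin{align}
\pt\f v+(\f v\cdot\nabla)\f v+\nabla p+\di\f T^E-\di\f T^L&=\f g,\qquad \di\f v=0,\label{nav}\\
\pt\f d+(\f v\cdot\nabla)\f d-\sk{\f v}\f d+\lambda\sy{\f v}\f d+\gamma\f q&=0.\label{dir}
\end{align}
\end{subequations}
The free energy is $\F(\f d)=\int_\Omega F(\f d,\nabla\f d)\de\f x$ with
\[
F(\f h,\f S)=\tfrac12\,\f S:\f\Lambda(\f h):\f S+W(\f h),\qquad W(\f h)=\tfrac1{4\varepsilon}(|\f h|^2-1)^2 .
\]
Its variational derivative and the Ericksen stress are
\begin{equation}\label{q}
\f q=F_{\f h}(\f d,\nabla\f d)-\di F_{\f S}(\f d,\nabla\f d),\qquad \f T^E=\nabla\f d^T F_{\f S}(\f d,\nabla\f d).
\end{equation}
With $\mu_*:=\mu_5+\mu_6-\lambda(\mu_2+\mu_3)$ and $\lambda_*:=\gamma(\mu_2+\mu_3)-\lambda$, the Leslie stress reads
\begin{align*}
\f T^L={}&\mu_1(\f d\cdot\sy{\f v}\f d)\,\f d\otimes\f d+\mu_4\sy{\f v}+\mu_*(\f d\otimes\sy{\f v}\f d)_{\rm sym}\\
&-\gamma(\mu_2+\mu_3)(\f d\otimes\f q)_{\rm sym}-(\f d\otimes\f q)_{\rm skw}.
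\end{align*}
We assume the usual dissipativity conditions $\mu_1,\mu_4,\mu_*,\gamma>0$ and $\lambda_*^2<4\gamma\mu_*$. Parodi's relation $\lambda_*=0$ is not required.

The tensor $\f\Lambda$ is symmetric and of class $\mathcal C^3$. For some $\sigma\in\{0,1\}$ and all $\f h,\f S$, we suppose that
\begin{gather}
\f S:\f\Lambda(\f h):\f S\ge c\jp{\f h}^{2\sigma}|\f S|^2,\qquad |D^j\f\Lambda(\f h)|\le C\jp{\f h}^{2\sigma-j}\quad(0\le j\le3),\label{ell}\\
\f S:\big(2\f\Lambda(\f h)+D\f\Lambda(\f h)[\f h]\big):\f S\ge c\jp{\f h}^{2\sigma}|\f S|^2.\label{sign}
\end{gather}

\begin{rem}[The Oseen--Frank energy]\label{rem:OF}\upshape
Off the unit sphere, we extend the Oseen--Frank energy as in \cite{masse},
\begin{equation}\label{OF}
2F_{OF}=k_1(\di\f d)^2+k_2|\curl\f d|^2+k_3|\f d|^2(\di\f d)^2+k_4(\f d\cdot\curl\f d)^2+k_5|\f d\times\curl\f d|^2
\end{equation}
with $k_i>0$. The Frank constants $k_1+k_3$, $k_2+k_4$ and $k_2+k_5$ can take any positive values. We claim that \eqref{OF} is covered.

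Put $\f a=(\nabla\f d)\f d-(\di\f d)\f d$ and $G=(\di\f d)^2+|\curl\f d|^2$, and consider the null Lagrangians $N_2=\di\f a=|\nabla\f d|^2-G$ and $N_4=\di(|\f d|^2\f a)$. With $\f b=\nabla\f d^T\f d$ and $\f p=\f d\times\curl\f d+(\di\f d)\f d$, we have $\f a=\f b-\f p$ and $|\f p|^2\le|\f d|^2G$. Hence
\[
N_4=|\f d|^2N_2+2\f b\cdot(\f b-\f p)\ge|\f d|^2|\nabla\f d|^2-\tfrac32|\f d|^2G .
\]
For $s=\frac23\min_ik_i$, it follows that $2F_{OF}+s(N_2+N_4)=\nabla\f d:(\f\Lambda_0+\f\Lambda_2(\f d)):\nabla\f d$, where $\f\Lambda_0\ge s$ is constant and $\f\Lambda_2(\f h)\ge s|\f h|^2$ is homogeneous of degree two. Thus \eqref{ell} and \eqref{sign} hold with $\sigma=1$. The null Lagrangians change $\F$ by a constant, and they change neither $\f q$ nor $\di\f T^E$, up to a gradient. This extends from smooth maps to maps of finite energy by approximating $\jp{\f d}\f d$ in $\f H^1$.
\end{rem}

The data and the initial and boundary conditions are
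\begin{equation}\label{data}
\begin{gathered}
\f v_0\in\f L^2_\sigma,\qquad \f d_0\in\f H^1\ \text{ with }\ \F(\f d_0)<\infty,\qquad \f g\in L^2((\f H^1_{0,\sigma})^*),\\
(\f v,\f d)(0)=(\f v_0,\f d_0),\qquad (\f v,\f d)=(\f 0,\f d_0)\ \text{ on }\partial\Omega\times(0,T).
\end{gathered}
\end{equation}
In particular, every unit vector field $\f d_0\in\f H^1$ is allowed. For brevity, let
\begin{align*}
K(\f d)\f\varphi:={}&(\f\varphi\cdot\nabla)\f d-\sk{\f\varphi}\f d+\lambda\sy{\f\varphi}\f d,\\
a_{\f d}(\f v,\f q;\f\varphi):={}&\mu_1(\f d\cdot\sy{\f v}\f d,\f d\cdot\sy{\f\varphi}\f d)+\mu_4(\sy{\f v},\sy{\f\varphi})\\
&+\mu_*(\sy{\f v}\f d,\sy{\f\varphi}\f d)-\lambda_*(\f q,\sy{\f\varphi}\f d).
\end{align*}
Then $(\f T^L,\nabla\f\varphi)-(\nabla\f d^T\f q,\f\varphi)=a_{\f d}(\f v,\f q;\f\varphi)-(\f q,K(\f d)\f\varphi)$. The dissipation
\[
\W_{\f d}(\f v,\f q):=a_{\f d}(\f v,\f q;\f v)+\gamma\|\f q\|^2
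\]
is a positive definite quadratic form in $\sy{\f v}$, $\sy{\f v}\f d$, $\f d\cdot\sy{\f v}\f d$ and $\f q$.

\begin{defi}\label{def:weak}
A pair $(\f v,\f d)$ is a \emph{weak solution} to \eqref{sys}, \eqref{data} if it attains the data, if
\begin{gather*}
\f v\in\mathcal C_w([0,T];\f L^2_\sigma)\cap L^2(\f H^1_{0,\sigma})\cap W^{1,2}((\f W^{1,6}_{0,\sigma})^*),\qquad \f d\in\mathcal C_w([0,T];\f H^1)\cap W^{1,2}(\f L^{6/5}),\\
\F(\f d)\in L^\infty(0,T),\qquad \f q\in L^2(\f L^2),\qquad \W_{\f d}(\f v,\f q)\in L^1(0,T),
\end{gather*}
where $\f q$ is the distribution \eqref{q}, and if for almost all $t$
\begin{align}
\langle\pt\f v,\f\varphi\rangle+((\f v\cdot\nabla)\f v,\f\varphi)+a_{\f d}(\f v,\f q;\f\varphi)-(\f q,K(\f d)\f\varphi)&=\langle\f g,\f\varphi\rangle&&\text{for all }\f\varphi\in\f W^{1,6}_{0,\sigma},\label{w1}\\
\pt\f d+K(\f d)\f v+\gamma\f q&=0&&\text{a.e. in }\Omega,\label{w2}\\
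(\f T^E,\nabla\f\varphi)&=(\nabla\f d^T\f q,\f\varphi)&&\text{for all }\f\varphi\in\mathcal C^\infty_{c,\sigma}.\label{w3}
\end{align}
It is \emph{suitable} if, for all $t\in[0,T]$,
\begin{equation}\label{energy}
\tfrac12\|\f v(t)\|^2+\F(\f d(t))+\int_0^t\W_{\f d}(\f v,\f q)\de s\le\tfrac12\|\f v_0\|^2+\F(\f d_0)+\int_0^t\langle\f g,\f v\rangle\de s .
\end{equation}
A \emph{strong solution} is a weak solution with $\vv\in\mathcal C^1([0,T]\times\overline\Omega)$ and $\dd\in\mathcal C^1([0,T];\mathcal C^2(\overline\Omega))$.
\end{defi}

Identity \eqref{w3} is not automatic, because $\f d(t)$ need not belong to $\f H^2$. Together with \eqref{w1}, it gives the momentum balance \eqref{nav} in conservation form.

\begin{theorem}[Existence]\label{thm:ex}
Assume \eqref{ell} and \eqref{sign}. For every $\varepsilon>0$ and all data \eqref{data}, system \eqref{sys} has a suitable weak solution. For almost all $t$, its director is locally H\"older continuous outside a relatively closed subset of $\Omega$ of $\Hm$-measure zero. In particular, this holds for the Oseen--Frank energy \eqref{OF} with arbitrary positive Frank constants.
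\end{theorem}

\begin{theorem}[Weak-strong uniqueness]\label{thm:ws}
Assume \eqref{ell}. If a suitable weak solution and a strong solution have the same data, then they coincide.
\end{theorem}

In the Beris--Edwards model, the director is replaced by a symmetric traceless matrix $\f Q$. The potential $W$ is $\frac a2\tr\f Q^2-\frac b3\tr\f Q^3+\frac c4(\tr\f Q^2)^2$ with $c>0$, shifted so as to be nonnegative. With $\f Q'=\f Q+\frac13\f I$ and a flow-alignment parameter $\xi\in\R$, the model consists of \eqref{w1}--\eqref{w3} with $a_{\f Q}(\f v,\f q;\f\varphi)=\mu_4(\sy{\f v},\sy{\f\varphi})$ and
\[
K(\f Q)\f\varphi=(\f\varphi\cdot\nabla)\f Q-(\xi\sy{\f\varphi}+\sk{\f\varphi})\f Q'-\f Q'(\xi\sy{\f\varphi}-\sk{\f\varphi})+2\xi\f Q'\tr(\f Q\nabla\f\varphi).
\]

\begin{theorem}[Beris--Edwards model]\label{thm:BE}
Theorems~\ref{thm:ex} and~\ref{thm:ws} hold for the Beris--Edwards model with any $\xi\in\R$ and any elastic tensor satisfying \eqref{ell} and \eqref{sign}. This includes the elastic energies
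\begin{equation}\label{LdG}
F_0(\nabla\f Q)+L_4\sum_{k,l}\f Q_{kl}\,\partial_k\f Q:\partial_l\f Q+L_5|\f Q|^2|\nabla\f Q|^2,
\end{equation}
where $F_0$ is a positive definite quadratic form, $L_4\in\R$ is arbitrary and $L_5>C(F_0)L_4^2$.
\end{theorem}

\begin{rem}\upshape
The parameter $\varepsilon$ is fixed, and we do not treat the limit $\varepsilon\to0$. The small-energy estimate of Theorem~\ref{thm:small} does not use \eqref{sign}. The compactness of Theorem~\ref{thm:comp} does, and its analogue for sphere-valued maps is false because of bubbling.
\end{rem}

\section{Properties of stationary solutions}

From now on, the order parameter $\f d$ takes values in $\R^\ell$ for some $\ell$. We first remove the weight in \eqref{ell}. The map $\Phi(\f h)=\jp{\f h}^\sigma\f h$ is a diffeomorphism of $\R^\ell$. Its derivative is symmetric, with eigenvalues between $\jp{\f h}^\sigma$ and $2\jp{\f h}^\sigma$. Let $\Psi=\Phi^{-1}$ and $\f w=\Phi(\f d)$. Then
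\[
\tfrac12\nabla\f d:\f\Lambda(\f d):\nabla\f d=e(\f w,\nabla\f w),\qquad e(\f y,\f S)=\tfrac12\,\f S:\f B(\f y):\f S,
\]
with a symmetric tensor $\f B$. By \eqref{ell}, there are $0<\alpha\le\beta$ such that
\begin{equation}\label{B}
\alpha|\f S|^2\le\f S:\f B(\f y):\f S\le\beta|\f S|^2,\qquad|\f S:D\f B(\f y)[\f u]:\f S|\le\beta\jp{\f y}^{-1}|\f u|\,|\f S|^2 .
\end{equation}
The dilation of $\f d$ corresponds to the vector field $\f Y(\f y)=D\Phi(\Psi(\f y))\Psi(\f y)$. By \eqref{sign}, after decreasing $\alpha$,
\begin{equation}\label{Y}
|\f Y(\f y)|\le2|\f y|,\qquad|D\f Y|\le C,\qquad e_{\f S}(\f y,\f S):D\f Y(\f y)\f S+e_{\f y}(\f y,\f S)\cdot\f Y(\f y)\ge\alpha|\f S|^2 .
\end{equation}
We write $e(\f w)$ for $e(\f w,\nabla\f w)$. The stress $\f T(\f w):=e(\f w)\f I-\nabla\f w^Te_{\f S}$ satisfies, in three dimensions,
\begin{equation}\label{trace}
\tr\f T(\f w)=e(\f w),\qquad|\f T(\f w)|\le Ce(\f w).
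\end{equation}

\begin{defi}
Let $U\subset\R^3$ be open and bounded. A map $\f w\in\f H^1(U)$ is a \emph{stationary solution} with right-hand side $\f f\in\f L^2(U)$ if
\begin{equation}\label{EL}
\int_Ue_{\f S}:\nabla\f u+e_{\f y}\cdot\f u\de\f x=(\f f,\f u)\quad\text{for all }\f u\in\f H^1_0\cap\f L^\infty,
\end{equation}
and if $\di\f T(\f w)=\nabla\f w^T\f f$ in the sense of distributions. Put $\eta:=\alpha/\beta$. A ball $B_r(\f x)\subset U$ is \emph{rough} if $\osc_{B_{r/2}(\f x)}\f w>\eta$. For $\eta_0>0$, a stationary solution belongs to $\Ss(\eta_0)$ if there is a radius $r_{\f w}>0$ such that
\[
\frac1r\int_{B_r(\f x)}e(\f w)\de\f x\ge\eta_0\qquad\text{for every rough ball with }r\le r_{\f w}.
\]
\end{defi}

No lower bound on $r_{\f w}$ is assumed. By truncation and \eqref{B}, identity \eqref{EL} extends to all $\f u\in\f H^1_0$ with $|\f u|\le C\jp{\f w}$.

We call a pair $(\f d,\f q)$ \emph{$\eta_0$-regular} if $\f w=\Phi(\f d)\in\Ss(\eta_0)$ on $\Omega$ with $\f f=D\Psi(\f w)(\f q-DW(\f d))$. Testing \eqref{EL} with $D\Phi(\f d)\f\psi$, $\f\psi\in\mathcal C_c^\infty$, then gives the formula for $\f q$ in \eqref{q}. Moreover, $\nabla\f w^Te_{\f S}=\f T^E$ and $\nabla\f w^T\f f=\nabla\f d^T\f q-\nabla W(\f d)$, so that \eqref{w3} holds. Note that $DW(\f d)$ is bounded in $\f L^2$ in terms of $\F(\f d)$.

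Given a number $\kappa\ge\|\f f\|$, we use the scale-invariant quantity
\[
\Theta(\f x,r):=\frac1r\int_{B_r(\f x)}e(\f w)\de\f x+\kappa\sqrt r
\]
and the Caccioppoli inequality
\begin{equation}\label{cacc}
\int_{B_\rho}|\nabla\f w|^2\de\f x\le L\Big(\rho^{-2}\int_{B_{2\rho}}|\f w-\f w_{2\rho}|^2\de\f x+\kappa^2\rho^2\Big),
\end{equation}
where $\f w_{2\rho}$ is the mean over $B_{2\rho}$. If $\osc_{B_{2\rho}}\f w\le\eta$, then \eqref{cacc} holds with $L=L_0(\alpha,\beta)$. To see this, test \eqref{EL} with $\zeta^2(\f w-\f w_{2\rho})$ for a cut-off function $\zeta$. The term with $e_{\f y}$ is at most $\frac\alpha2\int\zeta^2|\nabla\f w|^2$ and can be absorbed.

\begin{lem}\label{lem:decay}
For every $L$ there are $\eta_1,C>0$, depending only on $L,\alpha,\beta,\ell$, with the following property. If a stationary solution on $B_r(\f x)$ satisfies \eqref{cacc} for all balls $B_{2\rho}\subset B_r(\f x)$ and if $\Theta(\f x,r)\le\eta_1$, then
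\[
r^{1/8}[\f w]_{\mathcal C^{1/8}(B_{r/2}(\f x))}\le C\,\Theta(\f x,r)^{1/2}.
\]
\end{lem}

\begin{proof}
We show that, for a fixed small $\tau$, we have $\Theta(\f x,\tau r)\le\tau^{1/4}\Theta(\f x,r)$ whenever $\Theta(\f x,r)$ is small enough. Otherwise there are counterexamples $\f w_n$ on $B_1$, with tensors $\f B_n$ obeying \eqref{B}, such that $t_n^2:=\Theta_n(0,1)\to0$. Let $\f\xi_n$ be $\f w_n/t_n$ minus its mean. Along a subsequence, $\f\xi_n\rightharpoonup\f\xi$ in $\f H^1$, and $\f B_n(\f w_n)$ converges boundedly almost everywhere to a constant tensor $\f B_0$. We have
\begin{equation}\label{xi}
\big|\di(\f B_n(\f w_n):\nabla\f\xi_n)\big|\le Ct_n|\nabla\f\xi_n|^2+|\f f_n|/t_n ,
\end{equation}
and the right-hand side tends to zero in $L^1$. Thus $\di(\f B_0:\nabla\f\xi)=0$, and $|\nabla\f\xi|\le C$ on $B_{1/2}$. By \eqref{cacc} and the compact embedding into $\f L^2$,
\[
\limsup_{n\to\infty}t_n^{-2}\Theta_n(0,\tau)\le CL\tau^2+\sqrt\tau<\tau^{1/4}
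\]
for small $\tau$, which is a contradiction. Iteration gives $\Theta(\f y,\rho)\le C(\rho/r)^{1/4}\Theta(\f x,r)$ for $\f y\in B_{r/2}(\f x)$ and $\rho\le r/2$. Morrey's Dirichlet growth theorem concludes the proof.
\end{proof}

In particular, the H\"older estimate holds on $B_{r/4}(\f x)$ whenever $B_r(\f x)$ is not rough and $\Theta(\f x,r)\le\eta_1(L_0)/2$.

\begin{lem}[Minimizers]\label{lem:min}
There is $\eta_0>0$, depending only on $\alpha,\beta,\ell$, with the following property. For $a>0$ and $\f z\in\f L^2$, the functional $\F(\f d)+\frac a2\|\f d-\f z\|^2$ has a minimizer with boundary values $\f d_0$, and for every minimizer the pair $(\f d,-a(\f d-\f z))$ is $\eta_0$-regular.
\end{lem}

\begin{proof}
In terms of $\f w$, the functional is $\int_\Omega e(\f w)+G(\f x,\f w)\de\f x$ with $|G_{\f y}(\f x,\f y)|\le C(1+|\f y|^3+|\f z(\f x)|)$. The direct method in $\Phi(\f d_0)+\f H^1_0$ gives a minimizer. Outer variations give \eqref{EL} with $\f f=-G_{\f y}(\cdot,\f w)$. Inner variations give the identity for $\f T(\f w)$, since $\f w\circ(\mathrm{id}+t\f X)$ is differentiable in $t$ with values in $\f L^2$ and continuous with values in $\f L^6$.

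For $\rho\le s<t\le2\rho$, compare $\f w$ with $\f w-\zeta(\f w-\f w_{2\rho})$, where $\zeta$ cuts off between $B_s$ and $B_t$. These competitors are bounded in $\f L^6$ independently of the ball. Hence there is a constant $\kappa\ge\|\f f\|$, independent of the ball, such that
\[
\int_{B_s}|\nabla\f w|^2\le C\int_{B_t\setminus B_s}|\nabla\f w|^2+\frac C{(t-s)^2}\int_{B_{2\rho}}|\f w-\f w_{2\rho}|^2+C\kappa\|\f w-\f w_{2\rho}\|_{L^2(B_{2\rho})}
\]
with $C=C(\alpha,\beta)$. Hole filling and the iteration lemma \cite[Lemma~6.1]{giusti} yield \eqref{cacc} with $L=L(\alpha,\beta)$. By Lemma~\ref{lem:decay}, there is $\eta_0>0$ such that no ball with $\Theta\le2\eta_0$ is rough. It remains to choose $r_{\f w}$ with $\kappa\sqrt{r_{\f w}}\le\eta_0$.
\end{proof}

\section{Small-energy regularity and compactness}

The next theorem removes the dependence on $r_{\f w}$.

\begin{theorem}\label{thm:small}
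Assume \eqref{B}. For every $\eta_0>0$ there is $\delta_0>0$, depending only on $\eta_0,\alpha,\beta,\ell$, such that the following holds. If $\f w\in\Ss(\eta_0)$ on $B_r(\f x)$ and $\Theta(\f x,r)\le\delta_0$, then $B_r(\f x)$ is not rough.
\end{theorem}

We use the following consequence of Smirnov's decomposition theorem \cite[Theorems~A and~C]{smirnov}. A finite vector measure on $\R^3$ whose divergence is a finite measure is a superposition, without cancellation of mass, of Lipschitz curves. Its total variation therefore vanishes on every purely $1$-unrectifiable set, and in particular on every $\Hm$-null set. For densities, tangent lines and the area formula, we refer to \cite[Chapter~2]{AFP}.

\begin{proof}
\emph{Step 1: choice of the scale.} Suppose that the assertion fails. Then there are solutions $\f w_n\in\Ss(\eta_0)$, with tensors obeying \eqref{B}, on rough balls for which $\Theta_n\to0$. We may assume $\kappa_n>0$. Let $t_n^2$ be the infimum of $\Theta_n$ over all rough balls contained in the given one. Then $t_n\to0$ and
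\[
t_n^2\ge\min\{\eta_0,\kappa_n\sqrt{r_{\f w_n}}\}>0 .
\]
We pick a rough ball with $\Theta_n\le2t_n^2$ and rescale it to $B_1$. Thus $B_1$ is rough, $\Theta_n(0,1)\le2t_n^2$, $\kappa_n\le2t_n^2$, and $\Theta_n\ge t_n^2$ on all rough balls in $B_1$.

\emph{Step 2: blow-up limits.} Let $U$ be either $B_1$ or the cylinder $Z=\{(\f x',x_3):|\f x'|<1,\ 0<x_3<1\}$. Consider a similarity $\f x\mapsto\f x_0+s\f O\f x$, with $\f O$ orthogonal, that maps $U$ into $B_1$. Then $s\le1$. The composition $\hat{\f w}_n$ of $\f w_n$ with this map is a stationary solution for a rotated tensor, which still obeys \eqref{B}. Its right-hand side has norm at most $2t_n^2$. Put
\[
\mu_n=t_n^{-2}e(\hat{\f w}_n)\de\f x,\qquad\f M_n=t_n^{-2}\f T(\hat{\f w}_n)\de\f x .
\]
By Step 1,
\begin{equation}\label{lower}
\mu_n(B_r(\f x))\ge r-2r^{3/2}\qquad\text{for every ball in $U$ that is rough for }\hat{\f w}_n .
\end{equation}
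A \emph{blow-up limit} is a weak$^*$ limit $(\mu,\f M)$ on $U$ of such pairs, along a subsequence of indices and a choice of similarities for which $\mu_n(U)$ is bounded. We determine its structure.

First, $\di\f M=0$, because $\di\f M_n=O(t_n)$ in $L^1$. As in Lemma~\ref{lem:decay}, the normalized maps $\f\xi_n$, that is, $\hat{\f w}_n/t_n$ minus the mean, converge weakly to a smooth solution $\f\xi$ of a system with constant coefficients. Let $e_0$ and $\f T_0$ be the energy density and the stress of $\f\xi$, so that $\di\f T_0=0$. The set
\[
\Sigma:=\{\f x\in U:\ \mu(\overline B_r(\f x))\ge r-2r^{3/2}\text{ whenever }\overline B_r(\f x)\subset U\}
\]
is closed in $U$ and has finite $\Hm$-measure. We observe:
\begin{itemize}
\item[($*$)] If $B_r(\f x)$ is not rough for all large $n$, then $\f\xi_n\to\f\xi$ uniformly and strongly in $\f H^1$ near $\f x$.
\end{itemize}
Indeed, Lemma~\ref{lem:decay} gives uniform H\"older bounds for $\f\xi_n$ near $\f x$. In view of \eqref{xi}, testing the equation for $\f\xi_n$ with $\zeta^2(\f\xi_n-\f\xi)$ then gives the strong convergence.

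By \eqref{lower}, ($*$) applies to every $\f x\notin\Sigma$. Together with \eqref{trace}, this shows that
\[
\mu=e_0\de\f x+\nu,\qquad\f M=\f T_0\de\f x+\f N,\qquad\di\f N=0,\qquad\tr\f N=\nu,\qquad|\f N|\le C\nu,
\]
where $\nu$ is concentrated on $\Sigma$. Since $e_0$ is locally bounded, $\liminf_{r\to0}\nu(\overline B_r(\f x))/r\ge1$ on $\Sigma$. Hence $\nu\ge\frac12\Hm|_\Sigma$.

We apply Smirnov's theorem to the rows of $\f N$, multiplied by cut-off functions. It shows that $\nu=\tr\f N$ vanishes on purely unrectifiable sets. Therefore $\Sigma$ is countably rectifiable and $\nu=\vartheta\,\Hm|_\Sigma$ with $\vartheta\ge\frac12$. At almost every point of $\Sigma$, with unit tangent $\f t$, the rescalings of $\f N$ converge to a constant matrix times the length measure on the tangent line. This limit is divergence-free, so the matrix annihilates $\f t^\perp$. Thus
\begin{equation}\label{N}
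\f N=(\f a\otimes\f t)\,\nu,\qquad\f a\cdot\f t=1 .
\end{equation}

For a blow-up limit of the sequence $\f w_n$ itself on $B_1$, the set $\Sigma$ is not empty. Otherwise ($*$) would give $\osc_{B_{1/2}}\f w_n=O(t_n)$, although $B_1$ is rough. We may thus define
\[
m:=\inf\{\operatorname{ess\,inf}_\Sigma\vartheta:\ \text{blow-up limits with }\Sigma\ne\emptyset\}\in[\tfrac12,\infty).
\]

\emph{Step 3: good cylinders.} Fix $\chi\in\mathcal C_c^\infty(\{|\f x'|<\frac12\})$ with $0\le\chi\le1$ and $\chi=1$ for $|\f x'|\le\frac14$. Fix also $\omega\in\mathcal C_c^\infty(\frac14,\frac34)$ with $\omega\ge0$ and $\int\omega=1$. Let $\varrho\in(0,\frac14)$ be a constant to be chosen. We call a similarity of $Z$ into $B_1$ \emph{$\delta$-good} for $\f w_n$ if
\begin{equation}\label{good}
\mu_n(Z)\le m+\delta,\qquad\mu_n(Z\cap\{|\f x'|>\varrho\})\le\varrho,\qquad\int\chi(\f x')\omega(x_3)\de(\f M_n)_{33}\ge\frac m2 .
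\end{equation}
For every $\delta>0$, such similarities exist for arbitrarily large $n$. To see this, take a blow-up limit and a point of $\Sigma$ that is typical in the above sense and has $m\le\vartheta<m+\delta$. Rescale about this point, with the third axis along $\f t$. By \eqref{N}, both $\mu$ and $\f M_{33}$ converge to $\vartheta$ times the length measure on the axis. So for some small scale, the inequalities \eqref{good} hold strictly for $(\mu,\f M)$, even with the two sets replaced by their closures. They then hold for large $n$ along the subsequence.

\emph{Step 4: limits of good cylinders.} Let $(\mu,\f M)$ be a blow-up limit along $\delta_n$-good similarities with $\delta_n\to0$. We claim that, if $\varrho$ is small,
\begin{equation}\label{line}
\mu=\nu=\f M_{33}=m\,\Hm|_{\{\f x_0'\}\times(0,1)}\qquad\text{for some }|\f x_0'|\le\varrho .
\end{equation}
The limit satisfies \eqref{good} with $\delta=0$. By the interior gradient estimate, $e_0\le Cm$ on the support of $\chi\omega$. Splitting this support at $|\f x'|=\varrho$, we get $\int\chi\omega|\f T_0|\de\f x\le C(\varrho+m\varrho^2)$.

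Let $\phi$ be the image of the measure $\chi\f N_{33}$ under the projection $\pi(\f x)=x_3$. The third row of $\f N$ is divergence-free, so $\phi'$ is the image of $\partial_1\chi\,\f N_{31}+\partial_2\chi\,\f N_{32}$, which has mass at most $C\varrho$. Hence $\phi$ is a function of bounded variation, and
\[
\phi\ge\int\omega\phi\de x_3-C\varrho\ge\frac m2-C(\varrho+m\varrho^2)>0\qquad\text{a.e. in }(0,1)
\]
for a suitable $\varrho=\varrho(\alpha,\beta,\ell)$. Since $\phi$ is concentrated on $\pi(\Sigma)$, this set has measure one. The definition of $m$ and the area formula give
\[
m\ge\mu(Z)\ge\nu(Z)\ge m\,\Hm(\Sigma)\ge m\int_\Sigma|\f t_3|\de\Hm\ge m\,|\pi(\Sigma)|=m .
\]
Thus $\mu=\nu$, $\Hm(\Sigma)=1$, and $\f t$ is vertical almost everywhere. By \eqref{N}, the third row of $\f N$ is $(0,0,\nu)$, and so $\partial_3\nu=0$. The support of $\nu$ is therefore a union of vertical segments of length one. As $\Hm(\Sigma)=1$, there is exactly one segment. The second inequality in \eqref{good} gives $|\f x_0'|\le\varrho$, and \eqref{line} is proved.

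\emph{Step 5: descent.} By Step 3, there are a subsequence and $\delta_n\to0$ such that each $\f w_n$ has a $\delta_n$-good similarity. As long as its scale $s$ exceeds $r_{\f w_n}$ and there is a $\delta_n$-good similarity of scale $s/2$, we pass to the latter. This stops after finitely many steps. We take a blow-up limit along the final similarities. It has the form \eqref{line}.

Suppose that $s\le r_{\f w_n}$ for infinitely many $n$. A fixed ball $B_r(\f x)\subset Z$ that is rough for one of these $\hat{\f w}_n$ satisfies $t_n^2\mu_n(B_r(\f x))\ge\eta_0r$, which is impossible for large $n$. So ($*$) applies everywhere along these indices and $\nu=0$. This contradicts \eqref{line}.

Hence, for large $n$, there is no $\delta_n$-good similarity of scale $s/2$. However, the maps $\f x\mapsto(\f x_0',0)+\f x/2$ and $\f x\mapsto(\f x_0',\frac12)+\f x/2$ send $Z$ to disjoint cylinders $Z^\pm\subset Z$. The corresponding rescaled measures have the masses $2\mu_n(Z^\pm)$. One of these is at most $\mu_n(Z)\le m+\delta_n$. Since $\mu_n(Z)\to m=\mu(Z)$, the $\mu_n$-measure of the complement of any neighborhood of the segment tends to zero. So both halves satisfy the second inequality in \eqref{good} for large $n$. For both halves, the integral in the third inequality tends to $m$. Thus one half is $\delta_n$-good, and this contradiction completes the proof.
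\end{proof}

We always take $\delta_0\le\eta_1(L_0)/2$, so that $\Theta(\f x,r)\le\delta_0$ implies the H\"older estimate on $B_{r/4}(\f x)$.

\begin{theorem}[Compactness]\label{thm:comp}
Assume \eqref{B} and \eqref{Y}. Let $\f w_n\in\Ss(\eta_0)$ on $\Omega$, with $\f w_n\rightharpoonup\f w$ in $\f H^1$ and $\f f_n\rightharpoonup\f f$ in $\f L^2$. Then $\f w_n\to\f w$ strongly in $\f H^1_{\rm loc}(\Omega)$, and $\f w\in\Ss(\delta_0/2)$ with right-hand side $\f f$.
\end{theorem}

\begin{proof}
Let $\kappa>\sup_n\|\f f_n\|$ and $\kappa\sqrt{r_0}=\delta_0/2$. It suffices to argue along a subsequence for which $e(\f w_n)\de\f x$ has a weak$^*$ limit $\mu$. The set
\[
\Sigma:=\{\f x\in\Omega:\ \mu(\overline B_r(\f x))\ge\delta_0r/2\text{ whenever }r\le r_0\text{ and }\overline B_r(\f x)\subset\Omega\}
\]
is closed in $\Omega$ and has finite $\Hm$-measure. Near every other point, Theorem~\ref{thm:small} and Lemma~\ref{lem:decay} give uniform convergence of $\f w_n$. Testing \eqref{EL} with $\zeta^2(\f w_n-\f w)$ then shows that $\f w_n\to\f w$ in $\f H^1_{\rm loc}(\Omega\setminus\Sigma)$. It remains to prove $\mu(\Sigma)=0$.

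Let $\varphi\in\mathcal C_c^\infty(\Omega)$ with $0\le\varphi\le1$. The compact set $\Sigma\cap\operatorname{supp}\varphi$ has finite length and hence zero capacity \cite[Section~4.7]{EG}. So there are Lipschitz functions $0\le\psi_j\le1$, each equal to one near this set, with $\psi_j\to0$ in $H^1(\Omega)$. Since $\f w_n$ need not be bounded, we add a logarithmic cut-off in the target. For $R>2$, let $\chi_R(s)$ be $0$ for $s\le R$, $\log(s/R)/\log R$ for $R\le s\le R^2$, and $1$ for $s\ge R^2$. Put
\[
\zeta_n=\varphi\,\theta_n,\qquad\theta_n=\max\{\psi_j,\chi_R(|\f w_n|)\}.
\]
Then
\[
|\f w_n|\,|\nabla\zeta_n|\le R^2|\nabla\psi_j|+\frac{|\nabla\f w_n|}{\log R}+|\nabla\varphi|\,|\f w_n|\,\theta_n .
\]
Since $\f w_n$ is bounded in $\f L^6$, we also have $\|\theta_n\|_{L^3}\le C(\|\psi_j\|_{H^1}+R^{-2})$. We test \eqref{EL} with $\zeta_n\f Y(\f w_n)$. By \eqref{Y},
\begin{align*}
\alpha\int_\Omega\zeta_n|\nabla\f w_n|^2\de\f x&\le C\int_\Omega|\nabla\f w_n|\,|\f w_n|\,|\nabla\zeta_n|+\zeta_n|\f f_n|\,|\f w_n|\de\f x\\
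&\le C\Big(R^2\|\psi_j\|_{H^1}+\frac1{\log R}+\frac1{R^2}\Big),
\end{align*}
with $C$ independent of $n$, $j$ and $R$. Near $\Sigma\cap\operatorname{supp}\varphi$ we have $\zeta_n=\varphi$. Letting $n\to\infty$, then $j\to\infty$, and then $R\to\infty$, we obtain $\int_\Sigma\varphi\de\mu=0$. This proves the strong convergence.

Both identities in the definition of a stationary solution now pass to the limit. Finally, let $B_r(\f x)\subset\Omega$ with $r\le r_0$ and $\int_{B_r(\f x)}e(\f w)<\delta_0r/2$. For $r'<r$ close to $r$ and large $n$, the ball $B_{r'}(\f x)$ is not rough for $\f w_n$, by Theorem~\ref{thm:small}. Hence $B_r(\f x)$ is not rough for $\f w$.
\end{proof}

In terms of the director, Theorem~\ref{thm:comp} says the following. Let $(\f d_n,\f q_n)$ be $\eta_0$-regular, with $\F(\f d_n)$ bounded, $\f d_n\to\f d$ and $\f q_n\rightharpoonup\f q$ in $\f L^2$. Then $\Phi(\f d_n)\to\Phi(\f d)$ in $\f H^1_{\rm loc}$, and $(\f d,\f q)$ is $\delta_0/2$-regular. We also need a version for time-dependent maps.

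\begin{lem}\label{lem:time}
Let $(\f d_n(t),\f q_n(t))$ be $\eta_0$-regular with $\F(\f d_n(t))\le C$ for almost all $t$. Suppose that $\f d_n\to\f d$ in $L^\infty(\f L^2)$ and $\f q_n\rightharpoonup\f q$ in $L^2(\f L^2)$. Then $\Phi(\f d_n)\to\Phi(\f d)$ and $\f d_n\to\f d$ in $L^2(\f H^1_{\rm loc})$, and $(\f d(t),\f q(t))$ is $\delta_0/2$-regular for almost all $t$.
\end{lem}

\begin{proof}
Let $\Omega'\Subset\Omega$ and $A>0$. By Theorem~\ref{thm:comp}, the uniformly bounded functions
\[
t\mapsto\mathbf 1_{\{\|\f q_n(t)\|\le A\}}\,\|\Phi(\f d_n(t))-\Phi(\f d(t))\|_{H^1(\Omega')}
\]
tend to zero almost everywhere. The set on which $\|\f q_n(t)\|>A$ has measure at most $C/A^2$. This gives the convergence.

By Fatou's lemma, for almost every $t$ some subsequence of $\f q_n(t)$ is bounded. So $(\f d(t),\hat{\f q}(t))$ is $\delta_0/2$-regular for some $\hat{\f q}(t)$. The strong convergence allows us to pass to the limit in the first identity of \eqref{q} as a distribution on $\Omega\times(0,T)$. Therefore $\hat{\f q}=\f q$.
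\end{proof}

\section{Proof of the main results}

Besides the assumptions on $\f\Lambda$, we use only the following properties of the model.
\begin{itemize}
\item[(i)] $W\ge0$ is a polynomial of degree four with $|\f h|^4\le C(1+W(\f h))$ and $D^2W\ge-C$.
\item[(ii)] $K(\f d)\f\varphi=(\f\varphi\cdot\nabla)\f d+\f P(\f d)\nabla\f\varphi$, where $\f P$ is a polynomial of degree at most two.
\item[(iii)] $a_{\f d}(\f v,\f q;\f\varphi)$ is a bilinear form with constant coefficients in $(\f R(\f d)\nabla\f v,\f q)$ and $\f R(\f d)\nabla\f\varphi$, where $\f R$ is a polynomial of degree at most two and $\sy{\f v}$ is a component of $\f R(\f d)\nabla\f v$. The dissipation $\W_{\f d}(\f v,\f q)$ is positive definite in $(\f R(\f d)\nabla\f v,\f q)$.
\end{itemize}
By Korn's inequality, $\W_{\f d}(\f v,\f q)$ then also controls $\|\f v\|_{H^1}^2$.

\subsection{Approximate solutions}

Let $V_n\subset\mathcal C^\infty_{c,\sigma}$ be increasing finite-dimensional spaces whose union is dense in $\f W^{1,6}_{0,\sigma}$. Let $J_n$ be extension by zero, followed by convolution with an even mollifier of width $1/n$ and restriction to $\Omega$. This operator is self-adjoint, is a contraction on every $\f L^p$, and is compact from $\f L^1$ to $\f L^2$. We consider
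\begin{align}
(\pt\f v,\f\varphi)+((\f v\cdot\nabla)\f v,\f\varphi)+a_{\f d}(\f v,J_n\f q;\f\varphi)-(J_n\f q,K(\f d)\f\varphi)&=\langle\f g,\f\varphi\rangle\quad\text{for }\f\varphi\in V_n,\label{a1}\\
\pt\f d+J_nK(\f d)\f v+\gamma\f q&=0,\label{a2}
\end{align}
where $\f v$ takes values in $V_n$, $\f v(0)$ is the $\f L^2$-projection of $\f v_0$, and $\f d$ has the data \eqref{data}.

\begin{lem}\label{lem:approx}
There is $\eta_0'>0$ such that, for every $n$, system \eqref{a1}, \eqref{a2} has a solution for which $(\f d(t),\f q(t))$ is $\eta_0'$-regular for almost all $t$ and, for all $t$,
\begin{multline}\label{aenergy}
\tfrac12\|\f v(t)\|^2+\F(\f d(t))+\int_0^t\W_{\f d}(\f v,J_n\f q)+\gamma\big(\|\f q\|^2-\|J_n\f q\|^2\big)\de s\\
\le\tfrac12\|\f v_0\|^2+\F(\f d_0)+\int_0^t\langle\f g,\f v\rangle\de s .
\end{multline}
\end{lem}

\begin{proof}
Let $\Pi$ be the radial retraction of $V_n$ onto the $\f L^2$-ball of a radius $R$ to be chosen. Let $h>0$ be a time step dividing $T$, $t_k=kh$ and $\f d^0=\f d_0$. Given $\f d^{k-1}$ and $\f v_h(t_{k-1})$, put $\f b^k=J_nK(\f d^{k-1})\Pi\f v_h(t_{k-1})$. For $s\in(0,h]$, let $\f d_s$ minimize
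\[
G_s(\f d)=\F(\f d)+\frac1{2\gamma s}\|\f d-\f d^{k-1}\|^2+\frac1\gamma(\f b^k,\f d-\f d^{k-1})
\]
with boundary values $\f d_0$. Define $\f e_s=(\f d_s-\f d^{k-1})/s$ and $\gamma\f q_s=-\f e_s-\f b^k$. By Lemma~\ref{lem:min}, the pair $(\f d_s,\f q_s)$ is $\eta_0$-regular. We set $(\f d^k,\f q^k)=(\f d_h,\f q_h)$ and let $\f v_h$ solve the ordinary differential equation \eqref{a1} on $(t_{k-1},t_k]$ with $(\f d,\f q)=(\f d^k,\f q^k)$.

\emph{Bounds.} By (i) and (ii), $\|\f b^k\|^2\le C(1+\F(\f d^{k-1}))$, where the constants in this proof may depend on $n$ and $R$. From $G_s(\f d_s)\le G_s(\f d^{k-1})$ we get
\[
\F(\f d_s)+\frac s{4\gamma}\|\f e_s\|^2\le\F(\f d^{k-1})+\frac s\gamma\|\f b^k\|^2 .
\]
The discrete Gronwall lemma bounds $\F(\f d_s)$, $\|\f b^k\|$ and $\sum_kh\|\f q^k\|^2$ uniformly in $h$, and $\|\f d_s-\f d^{k-1}\|\le C\sqrt h$. Testing \eqref{a1} with $\f v_h$ shows that $\f v_h$ exists globally and is bounded. It is then bounded in $W^{1,2}(V_n)$.

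\emph{Discrete energy inequality.} Comparing minimizers at two values of $s$ shows that $\|\f d_s-\f d^{k-1}\|$ is nondecreasing and that $s\mapsto\min G_s$ is locally Lipschitz with derivative $-\|\f e_s\|^2/(2\gamma)$ almost everywhere. Moreover, $\min G_s\le\F(\f d^{k-1})$, and $\|\f e_h\|^2+2(\f b^k,\f e_h)=\gamma^2\|\f q^k\|^2-\|\f b^k\|^2$. Hence
\begin{equation}\label{DG}
\F(\f d^k)+\frac1{2\gamma}\int_0^h\gamma^2\|\f q^k\|^2-\|\f b^k\|^2+\|\gamma\f q_s+\f b^k\|^2\de s\le\F(\f d^{k-1}).
\end{equation}

\emph{The limit $h\to0$.} By the Arzel\`a--Ascoli theorem, along a subsequence, $\f v_h\to\f v$ uniformly, and the piecewise affine interpolant of $\f d^k$ converges in $\mathcal C([0,T];\f L^2)$ to some $\f d$. The piecewise constant interpolant and the variational interpolant $t_{k-1}+s\mapsto\f d_s$ have the same uniform limit. The piecewise constant interpolant of $\f q^k$ converges weakly in $L^2(\f L^2)$ to some $\f q$. Since $J_n$ is compact, that of $\f b^k$ converges in $\f L^2$, boundedly and for every $t>0$, to $\f b=J_nK(\f d)\Pi\f v$.

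By Lemma~\ref{lem:time}, the pair $(\f d(t),\f q(t))$ is $\eta_0'$-regular for almost all $t$, with $\eta_0'=\delta_0(\eta_0)/2$, and the gradients of the piecewise constant interpolants converge strongly in $L^2(\f L^2_{\rm loc})$. So \eqref{a1} holds in the limit, and $\pt\f d+\f b+\gamma\f q=0$.

Fix a typical $t=t_{k-1}+s$. Along any subsequence on which $\f q_s$ is bounded, it converges weakly to the variational derivative of $\F$ at $\f d(t)$, by Theorem~\ref{thm:comp}. This derivative is $\f q(t)$. Thus $\|\gamma\f q(t)+\f b(t)\|\le\liminf\|\gamma\f q_s+\f b^k\|$. We sum \eqref{DG} and use Fatou's lemma and weak lower semicontinuity to obtain
\[
\F(\f d(t))+\int_0^t\gamma\|\f q\|^2+(\f q,\f b)\de s\le\F(\f d_0)\qquad\text{for all }t .
\]
We add \eqref{a1} tested with $\f v$. As long as $\|\f v\|\le R$, the terms $(J_n\f q,K(\f d)\f v)$ cancel and we get \eqref{aenergy}. This inequality bounds $\|\f v(t)\|$ in terms of the data alone. If $R$ exceeds that bound, the retraction is never active.
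\end{proof}

\subsection{Existence}

\begin{proof}[Proof of Theorem~\ref{thm:ex}]
Let $(\f v_n,\f d_n,\f q_n)$ be given by Lemma~\ref{lem:approx}. By \eqref{aenergy}, $\f v_n$ is bounded in $L^\infty(\f L^2)\cap L^2(\f H^1)$, $\Phi(\f d_n)$ is bounded in $L^\infty(\f H^1)$, and $\f q_n$ and $\f R(\f d_n)\nabla\f v_n$ are bounded in $L^2(\f L^2)$. By \eqref{a2}, $\pt\f d_n$ is bounded in $L^2(\f L^{6/5})$. By \eqref{a1}, $\pt(\f v_n,\f\varphi)$ is bounded in $L^2(0,T)$ for every fixed $\f\varphi\in\bigcup_kV_k$. The Aubin--Lions argument gives a subsequence with
\begin{gather*}
\f v_n\to\f v\ \text{ in }\mathcal C_w([0,T];\f L^2_\sigma)\cap L^2(\f L^2),\qquad\f v_n\rightharpoonup\f v\ \text{ in }L^2(\f H^1),\\
\f d_n\to\f d\ \text{ in }\mathcal C([0,T];\f L^p)\text{ for }p<6,\qquad\f q_n\rightharpoonup\f q\ \text{ and }\ J_n\f q_n\rightharpoonup\f q\ \text{ in }L^2(\f L^2).
\end{gather*}
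Products of a strongly and a weakly convergent factor show that $\f R(\f d_n)\nabla\f v_n\rightharpoonup\f R(\f d)\nabla\f v$ in $L^2(\f L^2)$ and $J_nK(\f d_n)\f v_n\rightharpoonup K(\f d)\f v$ in $L^2(\f L^{6/5})$. This gives \eqref{w2}.

Lemma~\ref{lem:time}, applied with $\eta_0'$, shows that $\nabla\f d_n\to\nabla\f d$ in $L^2(\f L^2_{\rm loc})$ and that $(\f d(t),\f q(t))$ is regular for almost all $t$. Hence \eqref{q} and \eqref{w3} hold. For $\f\varphi\in V_k$, which has compact support, $K(\f d_n)\f\varphi$ and $\f R(\f d_n)\nabla\f\varphi$ converge strongly in $L^2(\f L^2)$. So we may pass to the limit in \eqref{a1}. All terms of \eqref{w1} other than the time derivative belong to $L^2((\f W^{1,6}_{0,\sigma})^*)$, and \eqref{w1} follows by density.

In \eqref{aenergy}, we drop the nonnegative term $\gamma(\|\f q_n\|^2-\|J_n\f q_n\|^2)$. The whole dissipation, including the mixed term, is a positive definite quadratic form in weakly convergent quantities. It is therefore lower semicontinuous, as is $\F$, and \eqref{energy} follows.

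Finally, by Theorem~\ref{thm:small} and Lemma~\ref{lem:decay}, for almost all $t$ the map $\f w=\Phi(\f d(t))$ is H\"older continuous near every $\f x$ with $\liminf_{r\to0}r^{-1}\int_{B_r(\f x)}e(\f w)=0$. As $e(\f w)\in L^1$, the remaining points form an $\Hm$-null set \cite[Section~2.4]{EG}.
\end{proof}

\subsection{Weak-strong uniqueness}

\begin{proof}[Proof of Theorem~\ref{thm:ws}]
Let $(\f v,\f d)$ be the suitable weak solution and $(\vv,\dd)$ the strong one, with $\qq\in\mathcal C^1([0,T];\mathcal C(\overline\Omega))$. Put $\f u=\f v-\vv$ and $\f z=\f d-\dd\in\f H^1_0$. The constants below depend on the strong solution and on $\sup_t\|\f d\|_{H^1}$. We define the relative energy
\[
\E:=\E_0+\frac A2\|\f z\|^2,\qquad\E_0:=\frac12\|\f u\|^2+\F(\f d)-\F(\dd)-(\qq,\f z).
\]
We have $(\qq,\f z)=D\F(\dd)[\f z]$. So the elastic part of $\E_0$ has the density
\[
\tfrac12\nabla\f z:\f\Lambda(\f d):\nabla\f z+\nabla\dd:(\f\Lambda(\f d)-\f\Lambda(\dd)):\nabla\f z+\tfrac12\nabla\dd:\big(\f\Lambda(\f d)-\f\Lambda(\dd)-D\f\Lambda(\dd)[\f z]\big):\nabla\dd .
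\]
By \eqref{ell}, this is at least $c\jp{\f d}^{2\sigma}|\nabla\f z|^2-C|\f z|^2$. In view of (i), we may fix $A$ so large that
\begin{equation}\label{coerc}
\E\ge c\big(\|\f u\|^2+\|\jp{\f d}^\sigma\nabla\f z\|^2+\|\f z\|^2\big).
\end{equation}

The product rule, justified by mollification in time, gives
\begin{align*}
\tfrac{\mathrm d}{\mathrm dt}\big[(\f v,\vv)-\tfrac12\|\vv\|^2\big]&=\langle\pt\f v,\vv\rangle+(\pt\vv,\f u),\\
\tfrac{\mathrm d}{\mathrm dt}\big[\F(\dd)+(\qq,\f z)\big]&=(\pt\f d,\qq)+(\pt\dd,\f q-\qq)+r,
\end{align*}
where $r=(\pt\qq,\f z)-(\f q-\qq,\pt\dd)$. The function $\pt\dd$ is Lipschitz in space and vanishes on $\partial\Omega$, so it is an admissible test function in \eqref{q}. Since $(\pt\qq,\f z)=D^2\F(\dd)[\f z,\pt\dd]$, we find
\[
-r=\int_\Omega\Big(DF(\f d,\nabla\f d)-DF(\dd,\nabla\dd)-D^2F(\dd,\nabla\dd)[(\f z,\nabla\f z)]\Big)\cdot(\pt\dd,\nabla\pt\dd)\de\f x .
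\]
By Taylor's formula, \eqref{ell} and (i), the integrand is bounded by $C(\jp{\f d}^{2\sigma}|\nabla\f z|^2+|\f z|^2+|\f z|^3)$. Hence $|r|\le C\E$.

Write $X=(\f v,\f q)$, $\tilde X=(\vv,\qq)$, $Y=X-\tilde X$ and
\[
b_{\f d}\big((\f v,\f q),(\f\varphi,\f\psi)\big):=a_{\f d}(\f v,\f q;\f\varphi)+\gamma(\f q,\f\psi)+(K(\f d)\f v,\f\psi)-(\f q,K(\f d)\f\varphi).
\]
The last two terms are antisymmetric, so $\W_{\f d}(X)-b_{\f d}(X,\tilde X)=\W_{\f d}(Y)+b_{\f d}(\tilde X,Y)$, and all terms in this identity are integrable in time. We test the equations for $(\f v,\f d)$ with $\tilde X$ and those for $(\vv,\dd)$ with $Y$. Together with \eqref{energy}, this yields
\[
\E_0(t)+\int_0^t\W_{\f d}(Y)\de s\le\int_0^tb_{\dd}(\tilde X,Y)-b_{\f d}(\tilde X,Y)-((\f u\cdot\nabla)\vv,\f u)-r\de s .
\]
For every polynomial $\f P$ of degree at most two, $\|\f P(\f d)-\f P(\dd)\|\le C\|\f z\|_{H^1}$. In the terms of $a$, we use the splitting
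\begin{align*}
&(\f R(\f d)\nabla\vv,\f R(\f d)\nabla\f u)-(\f R(\dd)\nabla\vv,\f R(\dd)\nabla\f u)\\
&\qquad=((\f R(\f d)-\f R(\dd))\nabla\vv,\f R(\f d)\nabla\f u)+(\f R(\dd)\nabla\vv,(\f R(\f d)-\f R(\dd))\nabla\f u)
\end{align*}
componentwise. By (ii) and (iii), it follows that
\[
|b_{\dd}(\tilde X,Y)-b_{\f d}(\tilde X,Y)|\le C\|\f z\|_{H^1}\W_{\f d}(Y)^{1/2}.
\]
Lastly, $\pt\f z=-K(\f d)\f u-(K(\f d)-K(\dd))\vv-\gamma(\f q-\qq)$ and $\|K(\f d)\f u\|_{L^{6/5}}\le C\|\f u\|_{H^1}$. Therefore
\[
\tfrac12\tfrac{\mathrm d}{\mathrm dt}\|\f z\|^2\le C\|\f z\|_{H^1}\W_{\f d}(Y)^{1/2}+C\|\f z\|_{H^1}^2 .
\]
Young's inequality and \eqref{coerc} give $\E(t)\le C\int_0^t\E\de s$. By Gronwall's lemma, $\E\equiv0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:BE}]
We identify the symmetric traceless matrices with $\R^5$. For solenoidal $\f\varphi$, the matrix $K(\f Q)\f\varphi$ is symmetric and traceless. Properties (i)--(iii) hold with $\f R(\f Q)\nabla\f v=\sy{\f v}$, so the above proofs apply.

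For \eqref{LdG}, we have $\f\Lambda=\f\Lambda_0+\f\Lambda_1(\f Q)+2L_5|\f Q|^2$, where $\f\Lambda_0$ is positive definite and $\f\Lambda_1$ is linear with $|\f\Lambda_1(\f Q)|\le C|L_4||\f Q|$. The tensor in \eqref{sign} is $2\f\Lambda_0+3\f\Lambda_1(\f Q)+8L_5|\f Q|^2$. By Young's inequality, both tensors are bounded below by $c\jp{\f Q}^2$ if $L_5>C(F_0)L_4^2$. Thus \eqref{ell} and \eqref{sign} hold with $\sigma=1$.
\end{proof}

\end{document}
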